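\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathcal K}
\newcommand{\Kb}{\overline{\mathcal K}}
\newcommand{\TT}{\mathcal T}
\newcommand{\Pic}{\operatorname{Pic}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\title{Finite-order meromorphic solutions and degree growth:\\
a proof of the Ablowitz--Halburd--Herbst criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ablowitz, Halburd and Herbst proposed that integrable difference equations
are those with sufficiently many meromorphic solutions of finite order.
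We prove that a birational system $w(z+1)=\Phi(z,w(z))$ of any dimension, with
meromorphic coefficients of finite order, has finite-order general solutions
if and only if the degrees of its iterates grow polynomially. In particular,
the non-autonomous discrete Painlev\'e equations have finite-order solutions
that satisfy no first-order equation over the coefficient field. In dimension
two we prove that a single such solution, if it grows faster than the
coefficients, forces the equation to be linearizable or to come from one of
Sakai's surfaces. We assume neither a special form of the equation nor
singularity confinement.
\end{abstract}

\section{Introduction}

Ablowitz, Halburd and Herbst \cite{AHH} suggested that the existence of
sufficiently many meromorphic solutions of finite order is the difference
analogue of the Painlev\'e property. This proposal was the main motivation for
difference Nevanlinna theory, developed by Halburd and Korhonen \cite{HK1} and
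by Chiang and Feng \cite{CF}. It raises two questions. Do integrable equations
have such solutions? Do such solutions force integrability? We answer both,
measuring integrability by degree growth as in Bellon and Viallet \cite{BV}.

\subsection{Previous results}

\emph{Necessity.} Yanagihara \cite{Yan} treated first-order equations; see also
\cite{KZ}. For second-order equations the main result is that of Halburd and
Korhonen \cite{HK2}. If
\begin{equation}\label{HK}
w(z+1)+w(z-1)=R(z,w(z))
\end{equation}
has an admissible solution of finite order, then either that solution satisfies
a Riccati equation, or \eqref{HK} transforms into one of a list of linearizable
and Painlev\'e equations. Other special families have been treated case by
case, for instance by Ronkainen \cite{Ron}. The growth hypothesis in the
underlying estimates has been relaxed to subexponential growth \cite{KTZZ,ZK}.

\emph{Existence.} The autonomous forms of the discrete Painlev\'e equations are
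solved by elliptic functions. The existence of finite-order solutions in the
non-autonomous case is left open in \cite[\S4]{HK2}. Rational and Riccati-type
solutions exist for special parameters (see e.g.\ \cite{Wen}). Meromorphic
solutions were constructed by Shimomura \cite{Shi} for several difference
Painlev\'e equations, and by Praagman \cite{Pra} for linear systems. To my
knowledge the finite-order problem has remained open, even for the first
discrete Painlev\'e equation.

\emph{Degree growth.} Diller and Favre \cite{DF} classified autonomous birational
maps of surfaces. Takenawa \cite{Tak} showed that the discrete Painlev\'e
equations of Sakai \cite{Sak} have at most quadratic degree growth. Mase
\cite{Mas} proved a converse for non-autonomous maps that are assumed to have
a space of initial conditions.

\subsection{Setting}

We study systems
\begin{equation}\label{eq}
w(z+1)=\Phi(z,w(z)),\qquad w=(w_1,\dots,w_m),
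\end{equation}
where $\Phi(z,\xi)$ is rational in $\xi\in\C^m$, has coefficients meromorphic
in $z\in\C$, and has a rational inverse $\Psi(z,\xi)$. This includes every
scalar equation of order $m$ that can be solved rationally for both its highest
and its lowest shift. Let $\K$ be the field generated over $\C$ by the
coefficients and their integer shifts. Put $\Phi_0=\mathrm{id}$ and, for $n\ge1$,
\[
\Phi_n(z)=\Phi(z+n-1)\circ\dots\circ\Phi(z),\qquad
\Phi_{-n}(z)=\Psi(z-n)\circ\dots\circ\Psi(z-1).
\]
Let $d_n$ be the degree of $\Phi_n$ as a map of $\PP^m$ over $\K$. For all but
countably many $z$ it is the degree of the complex map $\Phi_n(z)$. We have
$d_{n+l}\le d_nd_l$ and $d_{-n}\le d_n^{m-1}$. The \emph{algebraic entropy} is
$\lim_{n\to+\infty}n^{-1}\log d_n$. Write
\[
D(r)=\max_{|n|\le r}d_n .
\]

Let $T(r,w)$ be the Nevanlinna characteristic of the curve $[1:w_1:\dots:w_m]$.
A non-constant meromorphic solution is \emph{admissible} if
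$T(r,c)=o(T(r,w))$ for each coefficient $c$ of $\Phi$, outside a set of finite
logarithmic measure. It is \emph{nondegenerate} if $w_1,\dots,w_m$ are
algebraically independent over $\K$. For a scalar equation this says that the
solution satisfies no algebraic difference equation of lower order over $\K$.

By a \emph{polydisc} $U\subset\PP^m$ we mean the image of the unit polydisc
under a projective transformation. A \emph{general solution over $U$} is a
meromorphic map $w:\C\times U\dashrightarrow\PP^m$, holomorphic near
$\{0\}\times U$, such that
\[
w(z+1,p)=\Phi(z,w(z,p)),\qquad w(0,p)=p .
\]
Its \emph{members} are the curves $w_p=w(\cdot,p)$. As for differential
equations, a general solution solves the initial value problem with analytic
dependence on the initial value.

\subsection{Results}

\begin{thm}[Existence]\label{A}
Suppose that the coefficients of \eqref{eq} have finite order. Let
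$U\subset\PP^m$ be a polydisc and let $\rho>0$. There are a general solution
over $U$ and a constant $C$ such that, for every $p\in U$, the member $w_p$ is
an admissible, nondegenerate meromorphic solution and:
\begin{enumerate}
\item[(i)] its components are algebraically independent over the field of all
meromorphic functions of order at most $\rho$, and $T(r,w_p)\ge r^\rho$ for
large $r$;
\item[(ii)] $T(r,w_p)\le r^C D(r+1)$ for all $r\ge2$.
\end{enumerate}
\end{thm}

Proposition \ref{converse} below is a converse to (ii). Together they give the
following criterion.

\begin{thm}[The criterion in every dimension]\label{B}
Suppose that the coefficients of \eqref{eq} have finite order. The following
are equivalent.
\begin{enumerate}
\item[(a)] The degrees $d_n$ grow at most polynomially.
\item[(b)] Every point of $\PP^m$ lies in a polydisc over which there is a
general solution whose members all have finite order.
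\end{enumerate}
\end{thm}

\begin{cor}\label{Cor}
Every discrete Painlev\'e equation, additive, multiplicative or elliptic, has
two-parameter families of admissible, nondegenerate meromorphic solutions of
finite order. In particular this holds, for all $a,b,c\in\C$, for
\[
w(z+1)+w(z)+w(z-1)=\frac{az+b}{w(z)}+c,\qquad
w(z+1)+w(z-1)=\frac{(az+b)w(z)+c}{1-w(z)^2}.
\]
Every linear system $Y(z+1)=A(z)Y(z)$, with $A$ meromorphic of finite order and
$\det A\not\equiv0$, has a meromorphic fundamental matrix of finite order.
\end{cor}

Here the Painlev\'e equations are written with step $z\mapsto z+1$. Their
coefficients are then built from polynomials, exponentials or theta functions
of $z$, and have finite order. The corollary follows from Theorem \ref{A},
since $d_n=O(n^2)$ by \cite{Tak} in the Painlev\'e case and $d_n=1$ in the
linear case.

In dimension two a single solution is enough, and the equations can be
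classified. Fix an extension $\sigma$ of the shift $z\mapsto z+1$ to the
algebraic closure $\Kb$. In the next two definitions we allow a birational
change of the dependent variables with coefficients in $\Kb$.

\begin{itemize}
\item The equation is \emph{linearizable} if some $\Phi_N$, $N\ge1$, becomes
either a projective linear map or a cascade of two Riccati equations
\[
(\eta_1,\eta_2)\mapsto\Bigl(\frac{a_1\eta_1+a_2}{a_3\eta_1+a_4},\
\frac{b_1\eta_2+b_2}{b_3\eta_2+b_4}\Bigr),\qquad a_i\in\Kb,\quad b_i\in\Kb(\eta_1).
\]
\item The equation is of \emph{Sakai type} if $\Phi$ becomes an isomorphism from
a generalized Halphen surface $X$ over $\Kb$ to its shift $X^\sigma$, acting
with infinite order on $\Pic X$.
\end{itemize}
A generalized Halphen surface \cite{Sak} is a smooth projective rational surface
with an effective anticanonical divisor whose components are all orthogonal to
$K_X$. The equations of Sakai type are the discrete Painlev\'e equations in the
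geometric sense of \cite{Sak,Mas}, together with their elliptically fibred
(QRT-type) special cases.

\begin{thm}[Second-order equations]\label{Dthm}
Let $m=2$. The following are equivalent.
\begin{enumerate}
\item[(1)] The algebraic entropy is zero.
\item[(2)] $d_n\le1+(d_1-1)n^2$ for all $n$.
\item[(3)] The equation is linearizable or of Sakai type.
\end{enumerate}
They are implied by:
\begin{enumerate}
\item[(4)] There is an admissible nondegenerate solution with
$\liminf_{r\to\infty}r^{-1}\log T(r,w)=0$.
\end{enumerate}
If the coefficients have finite order, then (1)--(4) are all equivalent to:
\begin{enumerate}
\item[(5)] There is an admissible nondegenerate solution of finite order.
\end{enumerate}
\end{thm}

The growth condition in (4) cannot be relaxed to $\log T(r,w)=O(r)$. The equation
$w(z+1)w(z-1)=w(z)^3$ has positive entropy and the nondegenerate solution
$\exp(\lambda^z)$, where $\lambda+\lambda^{-1}=3$.

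We do not determine the least possible order of a solution, and we do not
classify degenerate solutions. We also do not decide whether a single
nondegenerate solution suffices when $m\ge3$.

The main new ingredient is the gluing construction of Section \ref{sec:con},
with the growth estimate of Section \ref{sec:growth}. Section \ref{sec:conv}
uses an argument of Lelong \cite[Ch.~1]{LG}. Section \ref{sec:one} uses Siu's
bigness criterion in the way it is used for heights in arithmetic dynamics
\cite{MW,Xie}. Section \ref{sec:class} adapts the method of \cite{DF} to
difference fields, and its last step corresponds to the main theorem of
\cite{Mas}.

\section{Notation and preliminaries}

We write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the Euclidean norm.
We put $\D_s=\{p\in\C^m:|p|<s\}$, and $B(a,s)$ is a disc in $\C$. The letter $C$
denotes positive constants that may change from line to line. Let
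$\omega=dd^c\log\|X\|$ be the Fubini--Study form, normalized by
$\int\omega^m=1$. For a holomorphic curve $w:\C\to\PP^m$ we use
\[
\mathcal A(r,w)=\int_{|z|<r}w^*\omega,\qquad
T(r,w)=\int_0^r\mathcal A(s,w)\,\frac{ds}s .
\]
Up to bounded terms, $T(r,w)$ lies between $\max_jT(r,w_j)$ and
$\sum_jT(r,w_j)$, and it is unchanged by a constant projective transformation.
If $W$ is an entire lift of $w$, the Riesz measure of $\log\|W\|$ is
$w^*\omega$ plus the divisor of zeros of $W$. Jensen's formula gives
\begin{equation}\label{jensen}
T(r,w)\le\frac1{2\pi}\int_0^{2\pi}\log\|W(re^{i\theta})\|\,d\theta+\mathrm{const}
\qquad(r\ge1).
\end{equation}
If $W(0)\ne0$ the constant is $-\log\|W(0)\|$. If $W$ has no zeros, equality holds.

\begin{lemma}\label{family}
Let $w$ be a general solution over $U$. There is a plurisubharmonic function
$\TT(\zeta,p)\ge0$ on $\C\times U$, depending only on $|\zeta|$ and $p$ and
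nondecreasing in $|\zeta|$, with the following properties. For every $p$ we have
$T(r,w_p)\le\TT(r,p)$ for $r\ge1$. For almost every $p$ we have
$\TT(r,p)\le T(r,w_p)+C$ for $r\ge1$, with $C$ independent of $p$.
\end{lemma}

\begin{proof}
Line bundles on $\C\times U$ are trivial, so $w$ has a holomorphic lift
$W:\C\times U\to\C^{m+1}$ whose zero set has codimension at least two. This set
misses $\{0\}\times U$ and projects to a null set in $U$. Dividing $W$ by a
function of $p$, we arrange that $1\le\|W(0,p)\|\le C$. Put
\[
\TT(\zeta,p)=\frac1{2\pi}\int_0^{2\pi}\log\|W(\zeta e^{i\theta},p)\|\,d\theta
\]
and apply \eqref{jensen}.
\end{proof}

\section{Construction of solutions}\label{sec:con}

It is enough to find a meromorphic $F$ on a vertical strip of width slightly
more than one, whose values near the two edges are related by \eqref{eq}. We
choose such values near the edges and join them by a meromorphic partition of
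unity. This creates many poles in the middle of the strip. In return, the error
at the edges is as small as we wish, and a contraction argument removes it.

After a projective transformation, $U=\D_1$. The parameter $p$ will range over
$\D_4$. Represent $\Phi$ and $\Psi$ by $(m+1)$-tuples $\hat\Phi(z,X)$ and
$\hat\Psi(z,X)$ of forms of degrees $d_1$ and $d_{-1}$, with entire coefficients
of finite order. Increasing $\rho$, we assume it is an integer larger than the
orders of all coefficients of $\Phi$, $\hat\Phi$ and $\hat\Psi$. Let
$\beta(z,\xi)$ and $\gamma(z,\xi)$ be the zeroth components of $\hat\Phi$ and
$\hat\Psi$ at $X=(1,\xi)$. They are denominators for $\Phi$ and $\Psi$.

Write $\beta=(z+1)^\ell\beta_1$, where $\beta_1$ has entire coefficients and
$\beta_1(-1,\cdot)\not\equiv0$. Fix a generic $q\in\C^m$, so that
\[
\beta_1(-1,q)\ne0,\qquad \gamma(z,b(z))\not\equiv0,\qquad
\text{where } b(z)=\Phi(z,q).
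\]

\subsection{A good vertical line}

Write $z=x+iy$. Given $x_0\in(-\frac23,-\frac13)$, an integer $k\ge1$ and
$\epsilon\in(0,\frac1{12})$, put
\[
\Lambda=\Lambda(y)=(1+y^2)^k,\qquad
\Omega_>=\{x>x_0-\epsilon/\Lambda\},\qquad
\Omega_<=\{x<x_0+\epsilon/\Lambda\},
\]
\[
\Omega=\Omega_>\cap\Omega_<,\qquad S=\Omega_>\cap(\Omega_<+1).
\]
Then $S\cap(S-1)=\Omega$, and $S$ contains the imaginary axis. Also
$x\le-\frac14$ on $\Omega$ and $x\ge\frac14$ on $\Omega+1$.

\begin{lemma}\label{line}
We can choose $x_0$, $k\ge2(\rho+m)$, $\epsilon$ and $C_1\ge1$ so that the
following holds for $z\in\Omega\cup(\Omega-1)$ and $|\xi|\le e^{-C_1\Lambda}$.
The denominators $\beta(z,q+\xi)$ and $\gamma(z,b(z)+\xi)$ have modulus at least
$e^{-C_1\Lambda}$. The maps $\Phi(z,q+\xi)$ and $\Psi(z,b(z)+\xi)$ are
holomorphic, bounded by $e^{C_1\Lambda}$, and $e^{C_1\Lambda}$-Lipschitz in $\xi$.
\end{lemma}

\begin{proof}
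Let $c\not\equiv0$ be entire of order less than $h$. Its nonzero zeros $\zeta$
satisfy $\sum|\zeta|^{-h}<\infty$. By the minimum modulus theorem
\cite[\S8.71]{Tit}, $\bigl|\log|c(z)|\bigr|\le|z|^h$ for large $z$ outside the
discs $B(\zeta,|\zeta|^{-h})$. By the Borel--Cantelli lemma, for almost every
$x_0$ the lines $x=x_0$ and $x=x_0-1$ contain no zero of $c$ and meet only
finitely many of the discs $B(\zeta,2|\zeta|^{-h})$. For such $x_0$, for $2k>h$
and for small $\epsilon$, it follows that
\[
\bigl|\log|c|\bigr|\le C\Lambda\quad\text{on }\Omega\cup(\Omega-1).
\]
Taking quotients, we get the same for any finite set of nonzero meromorphic
functions of finite order.

Apply this to $\beta(z,q)$, to $\gamma(z,b(z))$, to the nonzero components of
$b$, and to the nonzero coefficients of $\hat\Phi$ and $\hat\Psi$. The numerators
and denominators of the two maps are then polynomials in $\xi$ with coefficients
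bounded by $e^{C\Lambda}$. The denominators have constant terms of modulus at
least $e^{-C\Lambda}$. The assertions follow for large $C_1$.
\end{proof}

\begin{lemma}\label{split}
There is $C_0$ such that every holomorphic $R$ on $\Omega$ with
$|R|\le e^{-\Lambda}$ can be written as $R=R_>-R_<$, where $R_>$ and $R_<$ are
holomorphic and bounded by $C_0$ on $\Omega_>$ and $\Omega_<$ respectively.
The splitting is linear and preserves holomorphic dependence on parameters.
\end{lemma}

\begin{proof}
Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-\frac12]$
and to $1$ on $[\frac12,\infty)$. Put $\eta=\vartheta((x-x_0)\Lambda/\epsilon)$,
so that $|\bar\partial\eta|\le C\Lambda$. The function $R\,\bar\partial\eta$,
extended by zero, is smooth and has norm at most $C$ in both $L^1(\C)$ and
$L^\infty(\C)$. Hence $\psi=\frac1{\pi z}*(R\,\bar\partial\eta)$ is bounded by
$C$ and satisfies $\bar\partial\psi=R\,\bar\partial\eta$. Take
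$R_>=\psi+(1-\eta)R$ and $R_<=\psi-\eta R$.
\end{proof}

\subsection{A meromorphic partition of unity}

Let $Q(z)=2(a_0^2-z^2)^k$. As $a_0\to+\infty$, $\arg(a_0^2-z^2)\to0$ uniformly
on $|x|\le3$. So we can fix $a_0>0$ with
\[
\Lambda\le\Re Q\le|Q|\le C\Lambda\qquad(|x|\le3).
\]
Put $E=e^{-MQ}$, where $M$ is fixed so large that
\begin{equation}\label{E}
5|E|\le e^{-3C_1\Lambda}\ \text{ on }|x|\le3,\qquad
\beta_1(-1,q+\xi)\ne0\ \text{ for }|\xi|\le5|E(-1)| .
\end{equation}
We also have $|E|\ge e^{-C\Lambda}$ on $|x|\le3$.

The polynomial $P(z)=\int_0^zQ$ is purely imaginary on the imaginary axis. Hence
for $|x|\le3$, $\Re P$ has the sign of $x$ and modulus at least $|x|\Lambda$.
Let $N\ge2$ be a large parameter. \emph{In the rest of this section the
constants $C$ do not depend on $N$.} Put
\[
t=\tanh(NP),\qquad \chi_0=1-t^{2\ell+2},\qquad
\chi_\pm=\tfrac12\,t^{2\ell+2}(1\pm t).
\]
Then $|t+1|\le4e^{-N\Lambda/2}$ on $\Omega$ and $|t-1|\le4e^{-N\Lambda/2}$ on
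$\Omega+1$. So $(\chi_-,\chi_0,\chi_+)$ is within $Ce^{-N\Lambda/2}$ of $(1,0,0)$
on $\Omega$, and of $(0,0,1)$ on $\Omega+1$. It equals $(0,1,0)$ at the zeros
of $t$.

Finally let $g=(g_1,\dots,g_m)$, where $g_j(z)=\exp(z^{4(\rho+j)})-1$. The orders
of the $g_j$ are strictly increasing and lie in $(\rho,2k]$. A meromorphic
function that is algebraic over functions of order at most $\rho'$ has order at
most $\rho'$. Therefore the $g_j$ are algebraically independent over the
functions of order at most $\rho$.

\subsection{Gluing}

Consider the Banach space of pairs of bounded holomorphic maps
$u:\Omega_>\times\D_4\to\C^m$ and $v:\Omega_<\times\D_4\to\C^m$, with the
supremum norm. We often suppress the argument $p$. For $(u,v)$ in the open unit
ball define
\begin{align*}
F_-(z)&=q+E(z)\bigl(p+u(z)\bigr),\\
F_+(z+1)&=\Phi\bigl(z,\,q+E(z)(p+v(z))\bigr),\\
F&=\chi_-F_-+\chi_0\,(p+g)+\chi_+F_+ .
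\end{align*}
The map $F$ is meromorphic on $S\times\D_4$. By Lemma \ref{line} and \eqref{E},
the maps $F_-$, $F_+$ and $p+g$ are holomorphic and bounded by $e^{C\Lambda}$ on
$\Omega\cup(\Omega+1)$. Hence
\begin{equation}\label{err}
|F(z)-F_-(z)|+|F(z+1)-F_+(z+1)|\le e^{(C-N/2)\Lambda}\qquad(z\in\Omega).
\end{equation}
Also $|F_+(z+1)-b(z)|\le e^{-2C_1\Lambda}$ on $\Omega$. So for large $N$ both
$F_+(z+1)$ and $F(z+1)$ lie within $e^{-C_1\Lambda}$ of $b(z)$. We can therefore
define a holomorphic map on $\Omega\times\D_4$ by
\[
R(z)=\frac{\Psi(z,F(z+1))-\Psi(z,F_+(z+1))-F(z)+F_-(z)}{E(z)} .
\]
Since $\Psi(z,F_+(z+1))=q+E(z)(p+v(z))$, we have
\begin{equation}\label{defect}
\Psi(z,F(z+1))-F(z)=E(z)\bigl(R(z)-u(z)+v(z)\bigr).
\end{equation}
By \eqref{err}, the Lipschitz bound for $\Psi$ and the lower bound for $|E|$,
\begin{equation}\label{Rsmall}
|R|\le e^{(C-N/2)\Lambda}\le\frac{e^{-\Lambda}}{4C_0}
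\end{equation}
once $N$ is large.

For fixed $(z,p)$, the value $R(z)$ is a holomorphic function of the four
vectors $u(z)$, $u(z+1)$, $v(z)$, $v(z-1)$. The estimate \eqref{Rsmall} holds
for all values of these vectors in $\D_1$. By Cauchy's estimate, this function
is Lipschitz with constant $e^{-\Lambda}/(2C_0)$ where the four vectors have
norm at most $\frac12$. By Lemma \ref{split}, the map
\[
(u,v)\longmapsto(R_>,R_<)
\]
sends the closed ball of radius $\frac12$ into the closed ball of radius
$\frac14$, with Lipschitz constant $\frac12$.

From now on $(u,v)$ is the fixed point of this map. Then $u-v=R$, so
\eqref{defect} vanishes. For large $N$, \eqref{err} also gives
\begin{equation}\label{open}
F(z,p)=q+E(z)\bigl(p+u^*(z,p)\bigr),\qquad |u^*|\le\tfrac12
\quad\text{on }\Omega\times\D_4 .
\end{equation}
Thus $\Phi(z,\cdot)$ is regular at $F(z)$, and
\begin{equation}\label{glued}
F(z+1)=\Phi(z,F(z))\qquad(z\in\Omega).
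\end{equation}
By \eqref{E}, $z^\ell F_+$ is holomorphic near $\{0\}\times\D_4$. Since $t(0)=0$
and $g(0)=0$, the map $F$ is holomorphic there too, and $F(0,p)=p$.

\subsection{Nondegeneracy and continuation}

Fix $p$. The denominator of $F_+$ is
\[
\tilde\beta(z)=\beta\bigl(z-1,\,q+E(z-1)(p+v(z-1))\bigr).
\]
It is holomorphic and bounded by $e^{C\Lambda}$ on $|x-x_0|\le1$. By Lemma
\ref{line}, $|\tilde\beta|\ge e^{-C_1\Lambda}$ on the line $x=x_0$. By Jensen's
formula, $\tilde\beta$ has at most $C\Lambda(y)$ zeros in $B(x_0+iy,\frac34)$.
So for $r\ge1$ it has at most $Cr^{2k+1}$ zeros on the segment $[-ir,ir]$.

On the same segment $t$ has at least $Nr^{2k+1}/C-1$ zeros, because
$|P(\pm ir)|\ge r^{2k+1}/C$. We now fix $N$ so large that all previous
requirements hold and, in addition,
\begin{equation}\label{interp}
F(\zeta,p)=p+g(\zeta)\ \text{ at no fewer than $r^{2k+1}$ points }
\zeta\in[-ir,ir]\qquad(r\ge1,\ p\in\D_4).
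\end{equation}

Let $\Pi(z,\xi)$ be a nonzero polynomial in $\xi$ with entire coefficients of
order at most $\rho$. Then $\Pi(z,p+g(z))$ is a nonzero entire function of order
at most $2k$. It cannot vanish at all the points in \eqref{interp}, so
$\Pi(z,F(z,p))\not\equiv0$. Hence, for each $p$, the components of $F(\cdot,p)$
are algebraically independent over the meromorphic functions of order at most
$\rho$. That field contains $\K$.

We may therefore define
\[
w(z+n,p)=\Phi_n(z,F(z,p))\qquad(z\in S,\ n\in\Z),
\]
and no denominator vanishes identically in $z$ for any $p$. By \eqref{glued}
these definitions agree on overlaps. We obtain a general solution over $\D_4$
whose members are all nondegenerate meromorphic solutions.

On the line $x=x_0$ the map $w_p$ is bounded, by \eqref{open}, while $g_1$ is
not. So the first component of $w_p-p-g$ is not identically zero. By
\eqref{interp} and the first main theorem,
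$T(r,w_p)\ge r^{2k+1}/C-O(r^{2k})$. This proves admissibility and Theorem
\ref{A}(i).

\section{Growth of the solutions}\label{sec:growth}

We now prove Theorem \ref{A}(ii). Constants may depend on all the choices made
above, but not on $n$, $r$ or $p$.

\subsection{The coefficients of the iterates}

Let $H$ be a nonzero form, or a nonzero $(m+1)$-tuple of forms, of degree $d$ on
$\C^{m+1}$. Put $\|H\|_\infty=\max_{|X|\le1}\|H(X)\|$, and let $\mu(H)$ be the
mean of $\log\|H\|$ over the unit torus. Then $\mu(GH)=\mu(G)+\mu(H)$ for a
scalar form $G$. Mahler's inequality \cite{Mah} says that the sum of the moduli
of the coefficients of a scalar form $H$ is at most $2^{(m+1)d}e^{\mu(H)}$. Hence
\begin{equation}\label{mahler}
\mu(H)\le\log\|H\|_\infty\le\mu(H)+Cd\qquad(d\ge1).
\end{equation}
If the coefficients of $H$ are entire functions of $z$, then $\mu(H)$ is
subharmonic in $z$.

Represent $\Phi_n$ by a tuple $\hat\Phi_n(z,X)$ of coprime forms of degree
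$d_n$, whose coefficients are entire and have no common zero. Take
$\hat\Phi_0=X$. Put $\mu_n(z)=\mu(\hat\Phi_n(z,\cdot))$, and let $\nu_n$ be the
Riesz measure of $\mu_n$.

\begin{lemma}\label{height}
$\nu_n(B(a,1))\le(2+|a|+|n|)^C\,D(|n|)$ for all $a\in\C$ and $n\in\Z$.
\end{lemma}

\begin{proof}
We treat $n\ge0$. The case $n\le0$ is the same, with $\Psi(z-1)$ in place of
$\Phi(z)$.

We have $\hat\Phi\circ\hat\Psi=J\cdot X$, where $J$ is a nonzero form with entire
coefficients of finite order. Let $c$ be a nonzero coefficient of $J$. For a
tuple $H$ of degree $d\ge1$,
\[
\|H\circ\hat\Phi\|_\infty\le\|H\|_\infty\|\hat\Phi\|_\infty^d,\qquad
\|J^dH\|_\infty\le\|H\circ\hat\Phi\|_\infty\|\hat\Psi\|_\infty^{dd_1}.
\]
With Mahler's inequality this gives
$|\mu(H\circ\hat\Phi(z))-\mu(H)|\le d\,\kappa(z)$, where
\[
\kappa=C\bigl(1+\log^+\|\hat\Phi\|_\infty+\log^+\|\hat\Psi\|_\infty+\log^+|1/c|\bigr).
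\]
All the functions involved have finite order, so
$\int_{B(a,2)}\kappa\le(2+|a|)^C$.

Now $\hat\Phi_n(z+1)\circ\hat\Phi(z)=G_n\hat\Phi_{n+1}(z)$ for a nonzero scalar
form $G_n$ with meromorphic coefficients. These coefficients have no poles,
because $\hat\Phi_{n+1}(z,\cdot)\not\equiv0$ for every $z$. So $\mu(G_n)$ is
subharmonic, and almost everywhere
\[
|\mu_{n+1}(z)+\mu(G_n)(z)-\mu_n(z+1)|\le d_n\kappa(z).
\]
Fix a smooth $\varphi\ge0$, supported in $B(0,2)$ and equal to $1$ on $B(0,1)$.
Put $I_n(a)=\int\varphi(z-a)\,d\nu_n$. Integrating against
$\Delta\varphi(z-a)$ and dropping the nonnegative contribution of $\mu(G_n)$, we get
\[
I_{n+1}(a)\le I_n(a+1)+d_n(2+|a|)^C .
\]
Since $I_0=0$, the lemma follows by iterating this inequality.
\end{proof}

\subsection{The area estimate}

The map $f=\cosh^{2\ell+3}(NP)\,\tilde\beta\cdot(1,F)$ is a holomorphic lift of
$F$ on $S\times\D_4$. Let $r\ge2$. For $z\in S$ with $|y|\le r+1$ we have
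$\log|f|\le r^C$. If moreover $x=x_0$, the zeroth component satisfies
$\log|f_0|\ge-r^C$, by the lower bounds for $|\tilde\beta|$ and $|\Re P|$.

Fix $n$ with $|n|\le r+1$, and consider the plurisubharmonic function
\[
V(z,p)=\log\|\hat\Phi_n(z,f(z,p))\| .
\]
For each $p$, the Riesz measure $\lambda_p$ of $V(\cdot,p)$ dominates the area
measure of the curve $z\mapsto w_p(z+n)$. By \eqref{mahler},
\begin{equation}\label{upper}
V(z,p)-\mu_n(z)\le d_nr^C\qquad(z\in S,\ |y|\le r+1,\ p\in\D_4).
\end{equation}

We also need a lower bound, which says that $F$ is usually not too close to the
indeterminacy set of $\Phi_n$. It comes from varying $p$. Let $a=x_0+iy$ with
$|y|\le r+1$. By \eqref{open} and Brouwer's fixed point theorem, the set
$\{F(a,p):|p|\le1\}$ contains the polydisc with centre $q$ and radius
$s=|E(a)|/2\ge e^{-r^C}$. A polynomial of degree $d$ that is bounded by $1$ on
this polydisc is bounded by $((1+|q|)/s)^d$ on $\D_1$ (the Bernstein--Walsh
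inequality). So there is $p^*$ with $|p^*|\le1$ and
\[
V(a,p^*)-\mu_n(a)\ge-d_nr^C .
\]
We have $\D_2\subset p^*+\D_3\subset\D_4$. The sub-mean value inequality on
$p^*+\D_3$, together with \eqref{upper}, now gives
\begin{equation}\label{lower}
\int_{\D_2}\bigl(\mu_n(a)-V(a,p)\bigr)\,dp\le d_nr^C .
\end{equation}

Let $|y_0|\le r$ and $\delta=\epsilon/(4\Lambda(r+1))$. Let
$\mathcal B'\subset\mathcal B$ be the discs with centre $x_0+\frac12+iy_0$ and
radii $\frac12+\delta$ and $\frac12+2\delta$. The closure of $\mathcal B$ lies in
$S\cap\{|y|\le r+1\}$. The disc $\mathcal B'$ contains the rectangle
$[x_0,x_0+1]\times[y_0-\delta,y_0+\delta]$. Let $I$ be the left side of this
rectangle.

Let $\mathcal G$ be the Green function of $\mathcal B$, and let $\varpi_a$ be
harmonic measure. For $a\in I$ the Poisson--Jensen formula gives
\[
\int_{\mathcal B}\mathcal G(a,\cdot)\,d\lambda_p
=\int_{\mathcal B}\mathcal G(a,\cdot)\,d\nu_n
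+\int_{\partial\mathcal B}(V-\mu_n)\,d\varpi_a+\mu_n(a)-V(a,p).
\]
The explicit formula for $\mathcal G$ shows that $\mathcal G\ge\delta^2/C$ on
$\mathcal B'\times\mathcal B'$, and that
$\mathcal G(a,\zeta)\le\log(2/|a-\zeta|)$. In particular the mean of
$\mathcal G(a,\zeta)$ over $a\in I$ is at most $C\log(1/\delta)$. Average the
formula over $a\in I$ and integrate over $p\in\D_2$. By Lemma \ref{height},
\eqref{upper}, \eqref{lower} and $\delta\ge r^{-C}$,
\[
\int_{\D_2}\lambda_p(\mathcal B')\,dp\le r^CD(r+1).
\]

The disc $|z|\le r$ is covered by at most $r^C$ discs of the form
$\mathcal B'+n$ with $|n|\le r+1$. Hence
\[
\int_{\D_2}\mathcal A(r,w_p)\,dp\le r^CD(r+1).
\]
The map $w$ is holomorphic near $\{|z|\le s_0\}\times\overline{\D_2}$ for some
$s_0\in(0,1)$. So $T(r,w_p)\le C+\mathcal A(r,w_p)\log(r/s_0)$ for $p\in\D_2$.
Finally, for $p\in\D_1$, Lemma \ref{family} and the sub-mean value inequality give
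\[
T(r,w_p)\le\TT(r,p)\le C\int_{\D_2}\TT(r,p')\,dp'\le r^CD(r+1).
\]
This completes the proof of Theorem \ref{A}. \qed

\section{General solutions bound the degrees}\label{sec:conv}

\begin{prop}\label{converse}
Let $U_1,\dots,U_s$ be polydiscs covering $\PP^m$, and let $w^i$ be a general
solution over $U_i$. There are compact sets $L_i\subset U_i$ and a constant $C$
such that, for all $n\in\Z$,
\[
d_n\le C(|n|+1)\sum_i\int_{L_i}\bigl(1+T(|n|+1,w^i_p)\bigr)\,dp .
\]
\end{prop}

\begin{proof}
Choose compact sets $L_i'\subset U_i$ that cover $\PP^m$. Choose smooth
functions $\varphi_i\ge0$ with compact support $L_i\subset U_i$, equal to $1$
near $L_i'$. With $W^i$ and $\TT^i$ as in Lemma \ref{family}, put
\[
M(z)=\sum_i\int_{U_i}\log\|W^i(z,\cdot)\|\;dd^c\varphi_i\wedge\omega^{m-1}.
\]
The mean of $M$ over the circle $|z|=r$ is at most
$C\sum_i\int_{L_i}\TT^i(r,p)\,dp$. Integration by parts gives
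\[
M(z)\ge\sum_i\int\varphi_i\;w^i(z,\cdot)^*\omega\wedge\omega^{m-1}\ge0,
\]
where each pull-back is integrated over the set on which the map is holomorphic.

There is $\delta\in(0,1)$ such that for $|z|<\delta$ the map $w^i(z,\cdot)$ is
holomorphic near $L_i$ and $C^1$-close to the identity. We may thus assume that
$w^i(z,\cdot)^*\omega\le2\omega$ on $L_i$, and that the image of
$\{\varphi_i=1\}$ contains $L_i'$. For almost every such $z$ we have
$w^i(z+n,\cdot)=\Phi_n(z)\circ w^i(z,\cdot)$ and $\deg\Phi_n(z)=d_n$. Changing
variables, we get
\[
M(z+n)\ge2^{1-m}\sum_i\int_{L_i'}\Phi_n(z)^*\omega\wedge\omega^{m-1}
\ge2^{1-m}d_n .
\]
Now integrate $M$ over the set $\{\,\bigl||z|-|n|\bigr|<1\}$, which contains
$B(n,\delta)$, and apply Lemma \ref{family}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Theorem \ref{A} shows that (a) implies (b). For the converse we use the
compactness of $\PP^m$ and Proposition \ref{converse}. It remains to show that
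if all members of a general solution over $U$ have finite order, then
$\TT(r,p)=O(r^C)$ uniformly on each compact set $L\subset U$.

Choose a polydisc $U'\Subset U$ and $s>0$ such that $U'$ contains all closed balls
of radius $s$ centred in $L$. The sets
\[
E_j=\{p\in U':\TT(r,p)\le r^j\text{ for all }r\ge2\}
\]
increase with $j$ and cover almost all of $U'$. Fix $j$ such that $E_j$ fills at
least half of each of these balls.

For large $\tau$, the set $\{(\zeta,p)\in\C\times U':\TT(\zeta,p)<\tau\}$ is a
pseudoconvex Hartogs domain $\{|\zeta|<R_\tau(p)\}$ with $R_\tau\ge1$. Thus
$-\log R_\tau$ is nonpositive, and it is plurisubharmonic or identically
$-\infty$. On $E_j$ it is at most $-j^{-1}\log\tau$. The sub-mean value
inequality gives $R_\tau\ge\tau^{1/(2j)}$ on $L$. Hence $\TT(r,p)=O(r^{2j})$
uniformly on $L$.
\end{proof}

Birationality is no real restriction in Theorem \ref{B}. For $n\ge0$ the
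arguments of this section apply to any dominant rational $\Phi$. If $\Phi$ has
topological degree $e$, then $e^n\le d_n^m$ by B\'ezout's theorem. So each of
(a) and (b) forces $e=1$.

\section{One solution suffices in dimension two}\label{sec:one}

In this section and the next, $m=2$ and the coefficients are arbitrary
meromorphic functions. Note that $d_{-n}=d_n$.

\begin{prop}\label{one}
Suppose that $d_{2n}\ge4d_n$ for some $n\ge1$. Then every admissible
nondegenerate solution satisfies $\liminf_{r\to\infty}r^{-1}\log T(r,w)>0$.
\end{prop}

\begin{proof}
Let $Y\subset(\PP^2_\K)^3$ be the closure of the image of
$(\mathrm{id},\Phi_n,\Phi_{-n})$. It is a geometrically integral surface. Let
$H,H_+,H_-$ be the three hyperplane classes on $Y$, and put $L=H_++H_-$. These
classes are nef, and
\[
L^2=2+2d_{2n}>8d_n=4\,L\cdot H .
\]
So there are integers $b>2a>0$ with $(aL)^2>2\,(aL)\cdot(bH)$.

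Siu's criterion \cite[Theorem 2.2.15]{Laz} says that if $L_1,L_2$ are nef
divisors on a projective surface and $L_1^2>2L_1\cdot L_2$, then $L_1-L_2$ is
big. It applies over $\Kb$, which is isomorphic to $\C$ as a field. Spaces of
sections commute with field extension. So for arbitrarily large $N$ there is a
nonzero section $\psi$ of $N(aL-bH)$ defined over $\K$.

Let $X_0,X_1,X_2$ be the coordinates on the first factor. Then
$\psi X_i^{N(b+1)}$ is a section of $N(H+aL)$. For large $N$, by Serre's
vanishing theorem, it is the restriction of a form $P_i$ of tridegree
$(N,Na,Na)$ with coefficients in $\K$.

Let $W$ be an entire lift of $w$ without zeros. By nondegeneracy,
$(w(z),w(z+n),w(z-n))$ is a generic point of $Y$ over $\K$, so $\psi$ does not
vanish at it. We obtain an equality of curves in $\PP^2$:
\[
\bigl[W_i(z)^{N(b+1)}\bigr]_{i=0,1,2}
=\bigl[P_i(z;W(z),W(z+n),W(z-n))\bigr]_{i=0,1,2}.
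\]
Clear the denominators of the coefficients $c$ of the $P_i$, apply
\eqref{jensen}, and divide by $N$. This gives
\begin{equation}\label{heightineq}
b\,T(r,w)\le a\,T(r,w(\cdot+n))+a\,T(r,w(\cdot-n))+O\Bigl(1+\sum_cT(r,c)\Bigr).
\end{equation}

For any curve $h$ we have $\mathcal A(r,h(\cdot+j))\le\mathcal A(r+|j|,h)$, and
therefore
\[
T(r,h(\cdot+j))\le(1+o(1))\,T(r+|j|,h)+O(1).
\]
Choose $s\ge n$ so that each $c$ is a rational function of shifts, by at most
$s$, of the coefficients of $\Phi$. By admissibility, \eqref{heightineq} becomes
\[
b\,T(r,w)\le(2a+o(1))\,T(r+s,w)
\]
outside a set of finite logarithmic measure. Such a set has density zero. Since
$b>2a$, there is $\eta>0$ such that the nonnegative function
$\log T(r+s,w)-\log T(r,w)$ is at least $\eta$ outside a set of density zero.
Integrating it over $[1,R-s]$ gives $s\log T(R,w)\ge(\eta-o(1))R$.
\end{proof}

Under hypothesis (4) of Theorem \ref{Dthm} we therefore have $d_{2n}<4d_n$ for
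all $n\ge1$. Then $d_{2^j}\le4^jd_1$, and the entropy is zero. So (4) implies (1).

\section{Classification}\label{sec:class}

We prove that (1), (2) and (3) in Theorem \ref{Dthm} are equivalent. We use
standard facts about surfaces from \cite[Ch.~V]{Har}.

Consider the automorphism of $\Kb(\xi_1,\xi_2)$ that equals $\sigma$ on $\Kb$
and sends $\xi$ to $\Phi(\xi)$. Its $n$th power sends $\xi$ to $\Phi_n(\xi)$.
A \emph{model} is a smooth projective surface $X$ over $\Kb$ with this function
field. The automorphism defines a birational self-map $f$ of the scheme $X$. It
is the map $\Phi:X\dashrightarrow X^\sigma$ followed by the isomorphism of
schemes $X^\sigma\to X$. That isomorphism is not $\Kb$-linear, but it respects
points, curves, blow-ups, intersection numbers and canonical classes, which is
all we shall use. We write $f=\pi_2\circ\pi_1^{-1}$ for a resolution
$\pi_1,\pi_2:\Gamma\to X$. We denote the indeterminacy set by $I(f)$ and the
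Picard number by $\varrho$.

Let $\mathcal Z$ be the direct limit of the groups $\Pic X$ over all models,
under pull-back. The intersection form, nefness, and the linear form
$K\cdot\alpha=K_X\cdot\alpha$ for $\alpha\in\Pic X$ are well defined on
$\mathcal Z$. The orthogonal complement of $\Pic X$ is negative definite.
Pull-back by $f$ is an automorphism $f^\bullet$ of $\mathcal Z$ that preserves
the intersection form, nefness and $K$. If $H$ is the class of a line and
$H_n=f^{\bullet n}H$, then $H_i\cdot H_j=d_{i-j}$.

\subsection{(3) implies (2)}

In each case of (3), some power of $f^\bullet$ fixes a nonzero nef class: that
of a line, that of a fibre of $\eta_1$, or $-K_X$. Summing over its orbit gives a
nonzero nef class $\theta$ fixed by $f^\bullet$. Then $H_i-H_j\in\theta^\perp$.
By the Hodge index theorem, $\alpha\mapsto\sqrt{-\alpha^2}$ is a seminorm on
$\theta^\perp$. Since $-(H_i-H_j)^2=2(d_{i-j}-1)$, the triangle inequality gives
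$\sqrt{d_n-1}\le|n|\sqrt{d_1-1}$. This is (2). Clearly (2) implies (1).

\subsection{(1) implies (3)}

\emph{Step 1: a stable model.} Choose a model $X$ and a resolution $\Gamma$ that
minimize $\varrho(\Gamma)-\varrho(X)$. We claim that no point of $I(f^{-1})$
reaches $I(f)$ under iteration of $f$.

Otherwise there is an orbit $p_0,\dots,p_l$ with $l\ge0$, $p_0\in I(f^{-1})$,
$p_l\in I(f)$, and $p_i\notin I(f)$ for $i<l$. These points are distinct. Let
$X'$ be the blow-up of $X$ at all $l+1$ of them. Let $\Gamma'$ be the blow-up of
$\Gamma$ at one point of $\pi_1^{-1}(p_i)$ for each $i<l$. Each of the two maps
$\Gamma'\to X$ contracts a curve onto every $p_i$, so both factor through $X'$.
But $\varrho(\Gamma')-\varrho(X')=\varrho(\Gamma)-\varrho(X)-1$, a contradiction.

A curve contracted by $f$ is mapped to a point of $I(f^{-1})$. So, by the claim,
only finitely many points reach $I(f)$ within any given number of steps. Hence
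pull-back of divisors commutes with iteration. In other words, if
$A=\pi_{1*}\pi_2^*$ on $\Pic X$, then for $n\ge0$ the class $A^n\alpha$ is the
orthogonal projection of $f^{\bullet n}\alpha$ to $\Pic X$.

\medskip
\emph{Step 2: an invariant nef class.} Let $h$ be an ample class on $X$. The
classes $A^nh$ are nef. For a large integer $C$ the class $CH-h$ is effective
on a common model, so
\[
0<A^nh\cdot h=f^{\bullet n}h\cdot h\le C^2d_n .
\]
On the nef cone, intersection with $h$ is comparable to a norm, and ample
classes span $\Pic X$. So $\|A^n\|=O(d_n)$, and by (1) the eigenvalues of $A$
have modulus at most $1$. By Kronecker's theorem some power $A^N$ has no
eigenvalues other than $0$ and $1$. For large $n$, $A^{Nn}h$ is then a nonzero
polynomial in $n$. Its leading coefficient $\theta_0$ is a rational nef class
with $A^N\theta_0=\theta_0$. The class $f^{\bullet N}\theta_0$ has the same
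square as its projection $\theta_0$, so $f^{\bullet N}\theta_0=\theta_0$.

For all $n\ge0$ we have
\[
(A^nh)^2\ge h^2>0,\qquad K\cdot A^nh\le K\cdot f^{\bullet n}h=K\cdot h .
\]
The second inequality holds because $f^{\bullet n}h$ is nef and the relative
canonical divisor of a resolution of $f^n$ is effective. If the polynomial is
constant, the first inequality gives $\theta_0^2>0$. Otherwise the second gives
$K\cdot\theta_0\le0$.

Let $\theta\in\mathcal Z$ be a positive multiple of
$\sum_{j=0}^{N-1}f^{\bullet j}\theta_0$. Then $\theta$ is nonzero, nef and fixed
by $f^\bullet$. Either $\theta^2>0$, or $\theta^2=0$ and $K\cdot\theta\le0$.

From now on let $X$ be a model of least Picard number with $\theta\in\Pic X$.
It has no $(-1)$-curve orthogonal to $\theta$, since such a curve could be
contracted.

\medskip
\emph{Step 3: the case $\theta^2=0$ and $K\cdot\theta<0$.} By Riemann--Roch,
$h^0(l\theta)\ge2$ for large $l$. The moving part of $|l\theta|$ is nef and
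orthogonal to $\theta$. By the Hodge index theorem it is proportional to
$\theta$. So it has square zero and no base points. Its Stein factorization is a
fibration $\eta_1:X\to\PP^1$, whose general fibre is rational because
$K\cdot\theta<0$.

The curves orthogonal to $\theta$ are exactly those contained in fibres. So $f$
maps general fibres to fibres, and it preserves the field $\Kb(\eta_1)$. By
Tsen's theorem the function field is $\Kb(\eta_1,\eta_2)$ for some $\eta_2$. An
automorphism of this field that preserves $\Kb$ and $\Kb(\eta_1)$ is a cascade
of two Riccati equations. So the equation is linearizable.

\medskip
\emph{Step 4: in the remaining cases $f$ is an automorphism of $X$.} Now either
$\theta^2>0$ or $\theta^2=K\cdot\theta=0$. We first show that
\begin{equation}\label{Knef}
K_X\cdot Z\ge0\quad\text{for every irreducible curve $Z\subset X$ with }
\theta\cdot Z=0 .
\end{equation}
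By the Hodge index theorem, either $Z^2<0$, or $\theta^2=0$ and $Z$ is
proportional to $\theta$. In the first case $K_X\cdot Z<0$ would make $Z$ a
$(-1)$-curve, which is excluded. In the second case $K_X\cdot Z=0$.

Let $\Gamma$ be the minimal resolution of $f$. Then
$\pi_1^*\theta=\pi_2^*\theta$. If $\pi_1$ is not an isomorphism, it contracts a
$(-1)$-curve $Z'$, which by minimality $\pi_2$ does not contract. The curve
$Z=\pi_2(Z')$ is orthogonal to $\theta$, and
$K_X\cdot Z\le K_\Gamma\cdot Z'=-1$. This contradicts \eqref{Knef}. So $\pi_1$
is an isomorphism. Comparing Picard numbers, so is $\pi_2$.

\medskip
\emph{Step 5: conclusion.} Suppose first that some power $f^N$ acts trivially on
$\Pic X$. Then it preserves every $(-1)$-curve, so it descends through
successive contractions to $\PP^2$ or to a Hirzebruch surface. There it is
projective linear or preserves a ruling. So the equation is linearizable.

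Suppose instead that $f$ has infinite order on $\Pic X$. If $\theta^2$ were
positive, $\theta^\perp$ would be a definite lattice and the order would be
finite. Hence $\theta^2=K_X\cdot\theta=0$. Since
$h^2(K_X+\theta)=h^0(-\theta)=0$, Riemann--Roch gives $h^0(K_X+\theta)\ge1$.
Every component of an effective divisor in this class is orthogonal to $\theta$.
So \eqref{Knef} gives
\[
K_X^2=K_X\cdot(K_X+\theta)\ge0 .
\]
By the Hodge index theorem $K_X$ is proportional to $\theta$. The canonical
class of a rational surface is not nef, so $-K_X$ is nef and $K_X^2=0$. By
Riemann--Roch, $-K_X$ is effective, and its components are orthogonal to $K_X$.
Thus $X$ is a generalized Halphen surface, and the equation is of Sakai type.

\begin{proof}[End of the proof of Theorem \ref{Dthm}]
We have shown that (1), (2) and (3) are equivalent, and that (4) implies (1).
If the coefficients have finite order, then (2) implies (5) by Theorem \ref{A}.
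Finally, (5) implies (4).
\end{proof}

\end{document}
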